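\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{main}[thm]{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\cO{\mathcal O}
\def\Ob{\mathcal O^\flat}
\def\cX{\mathcal X}
\def\fm{\mathfrak m}
\def\tx{\tilde\xi}

\title{Bockstein Classes on Products\\ and the Integral Hodge Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that any torsion in the cohomology of a smooth complex projective variety $X$ leads to a counterexample to the integral Hodge conjecture: the conjecture fails on the product of $X$ with any $3\dim X+5$ curves of positive genus. If $X$ has $p$-torsion and semistable reduction at $p$, it fails on $X\times X\times\Gamma$ for every such curve $\Gamma$. It also fails on any product of three varieties that have semistable reduction at $p$ and a summand $\Z/p$ in their cohomology. The last result extends the example of Atiyah and Hirzebruch to varieties on which the Steenrod operations detect nothing. The obstruction is a rational weight on mod $p$ cohomology, defined by integral $p$-adic Hodge theory.
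\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a prime. A \emph{variety} will be smooth, projective and connected over $\mathbb C$. Atiyah and Hirzebruch \cite{ah} found the first non-algebraic torsion class by applying a Steenrod operation to the Bockstein of $u_1\times u_2\times u_3$, where the $u_i$ are the degree one classes of three copies of $B\Z/p$. Motivic cohomology explains their example. By the computations of Voevodsky \cite{v} for $B\mu_p$ and of Nie \cite{nie} for lens spaces, $u_i$ and its Bockstein have the same weight. The class of Atiyah and Hirzebruch then has degree $4$ and weight $3$, while an algebraic class of degree $4$ has weight $2$.

This explanation uses a K\"unneth formula for motivic cohomology, which lens spaces satisfy and most varieties do not. In this paper we replace the motivic weight by one that can be computed on products, and obtain the same conclusion for general varieties with torsion.

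We fix an isomorphism of $\mathbb C$ with the completed algebraic closure $C$ of $\mathbb Q_p$; any choice is allowed. A variety is \emph{semistable at $p$} if it has a projective semistable model over the ring of integers of $C$ (see Section \ref{s2}). Varieties with good reduction are semistable at $p$, and so are all curves. The semistable reduction conjecture predicts that all varieties are.

The \emph{level} of a nonzero class $\alpha\in H^n(X,\F_p)$ is $\ell(\alpha)=n-2c$, where $c$ is the largest codimension of a closed algebraic subset off which $\alpha$ vanishes. The level of an integral class is that of its reduction mod $p$. A torsion class of even degree and positive level is a Hodge class which is not algebraic, even modulo $p$.

\begin{main}\label{main}
Let $X$ be a variety of dimension $d$ such that $H^*(X,\Z)$ has nonzero $p$-torsion.
\begin{enumerate}
\item Let $\Gamma_1,\dots,\Gamma_m$ be any curves of positive genus, with $m\geq 3d+5$. Then $X\times\Gamma_1\times\dots\times\Gamma_m$ carries a non-algebraic torsion class of even degree.
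\item If $X$ is semistable at $p$, then $X\times X\times\Gamma$ carries such a class for every curve $\Gamma$ of positive genus.
\end{enumerate}
Let $X_1,X_2,\dots$ be varieties that are semistable at $p$, such that $\Z/p$ is a direct summand of each $H^*(X_i,\Z)$.
\begin{enumerate}
\setcounter{enumi}{2}
\item The product $X_1\times X_2\times X_3$ carries a non-algebraic class of order $p$ and even degree. In particular the integral Hodge conjecture fails on $X_1^3$.
\item For $s\geq 3$, the product $X_1\times\dots\times X_s$ carries a class of order $p$ and even degree whose level is at least $(s-2)/2$.
\end{enumerate}
\end{main}

Part 1 makes no assumption on the reduction of $X$. No part assumes that a factor is general in moduli, or that a reduction is ordinary. The factors may be rigid, and the curves may have complex multiplication.

Totaro \cite{t} interpreted the obstruction of \cite{ah} in complex cobordism, and Soul\'e and Voisin \cite{sv} found non-algebraic torsion classes that escape it. Closest to parts 1 and 2 is the theorem of Benoist and Ottem \cite{bo} on the product of an Enriques surface with a very general curve. It was extended by Colliot-Th\'el\`ene \cite{ct} and Kok \cite{kok}. These arguments degenerate the second factor. Diaz \cite{d} gave examples over number fields, and Sato and Yamazaki \cite{sy} found a surface whose square violates the conjecture.

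The idea of using reduction at $p$ to bound the support of a mod $p$ class is due to Bloch and Esnault \cite{be} in the ordinary case. Farb, Kisin and Wolfson \cite{fkw} used prismatic cohomology to show that classes survive at the generic point. Our weight comes from the complexes $A\Omega$ of Bhatt, Morrow and Scholze \cite{bms} and of \v Cesnavi\v cius and Koshikawa \cite{ck}. It is analogous to Fargues's degree of a finite flat group scheme \cite{f}. What we add is an estimate for supports of any codimension on any model, and its interplay with the Bockstein and Poincar\'e duality.

Section \ref{s2} lists the results that we quote. Sections \ref{s3} and \ref{s4} attach a module to each model and prove the estimate (Theorem \ref{support}). Section \ref{s5} defines the weight and uses it to bound levels (Theorem \ref{level}), and Section \ref{s6} treats curves (Theorem \ref{curve}). The Main Theorem is proved in Section \ref{s7}. In Section \ref{s8} we compare our obstruction with the topological one and say what remains open.

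\section{Some background}\label{s2}

We write $H^*(X)$ for $H^*(X,\F_p)$, and identify singular and \'etale cohomology with finite coefficients. We write $\beta$ for the Bockstein of $H^*(X)$, and $\int$ for evaluation on the fundamental class. For a fixed $j\geq 1$, let
$$\delta:H^n(X,\Z/p^j)\to H^{n+1}(X,\Z)$$
be the connecting map. Its reduction mod $p^j$ is a derivation, which is $\beta$ when $j=1$.

\begin{lem}\label{pair}
Let $X$ have dimension $d$, and suppose that $\Z/p^j$ is a direct summand of $H^*(X,\Z)$. Then there are $u,u'\in H^*(X,\Z/p^j)$ with $\deg u+\deg u'=2d-1$ such that $\int\delta u\cdot u'$ and $\int u\cdot\delta u'$ are units.
\end{lem}

\begin{proof}
Choose a homogeneous generator of such a summand. It has the form $\delta u$, and its image in $H^*(X,\Z/p^j)$ has order $p^j$. Poincar\'e duality gives $u'$ with $\int\delta u\cdot u'=1$. As $H^{2d}(X,\Z)$ is torsion free, $\delta(uu')=0$. Hence $\int u\cdot\delta u'=\pm1$.
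\end{proof}

We call $(u,u')$ a \emph{dual pair}. The notion is symmetric in $u$ and $u'$.

Let $\cO$ be the ring of integers of $C$, and $\kappa$ its residue field. Let $C^\flat\supset\Ob\supset\fm$ be the tilt of $C$, its ring of integers and its maximal ideal. Note that $\fm^2=\fm$. Put $A=W(\Ob)$, with Frobenius $\varphi$, and
$$\mu=[\epsilon]-1,\qquad \tx=\varphi(\mu)/\mu,$$
where $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$. Then $A/p=\Ob$ and $A/\tx\cong\cO$, and $\tx\equiv\mu^{p-1}$ mod $p$. We normalize the valuation $v$ of $C^\flat$ by $v(\mu)=1$. Its value group is $\mathbb Q$. For $t\in\mathbb Q$, the symbol $\mu^t$ denotes an element of $C^\flat$ of valuation $t$. Reductions of complexes, such as $P/p$, are derived.

A \emph{model} of $X$ is a flat projective $\cO$-scheme $\cX$ with generic fibre $X$. It may be arbitrarily singular. Sheaves on the special fibre $\cX_\kappa$ are \'etale sheaves. Let $\nu$ be the specialization map from the pro-\'etale site of the adic space of $X$ to the \'etale site of $\cX_\kappa$, and put
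$$K=K_\cX=R\nu_*\mathbb A_{\rm inf}.$$
This is a commutative algebra in the derived category of sheaves of $A$-modules on $\cX_\kappa$. It lies in degrees $\geq0$ and is contravariant in $\cX$.

\begin{thm}[{\cite{sch}, \cite[Theorem 5.7]{bms}}]\label{comp}
The cone of the natural multiplicative map
$$R\Gamma(X,\Z_p)\otimes^L_{\Z_p}A\to R\Gamma(\cX_\kappa,K)$$
has cohomology killed by $W(\fm)$. In particular the kernel and cokernel of $H^*(X)\otimes\Ob\to H^*(\cX_\kappa,K/p)$ are killed by $\fm$.
\end{thm}

For a complex $P$ of $\mu$-torsion free sheaves of $A$-modules, $\eta_\mu P$ is the subcomplex of $P[1/\mu]$ with
$$(\eta_\mu P)^i=\{x\in\mu^iP^i:\ dx\in\mu^{i+1}P^{i+1}\}.$$
By \cite[Section 6]{bms}, this induces a functor $L\eta_\mu$ on the derived category. It is lax symmetric monoidal and commutes with inverse images of sheaves, compatibly with the natural map $L\eta_\mu P\to P[1/\mu]$. That map becomes an isomorphism on inverting $\mu$. From the definition, multiplication by $\mu^i$ gives a map
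\begin{equation}\label{trunc}
\mu^i:\tau_{\leq i}P\to L\eta_\mu P .
\end{equation}
For any model we put $A\Omega=L\eta_\mu K$.

A model of relative dimension $d$ is \emph{semistable} if, \'etale locally, it has an \'etale map to the spectrum of
$$\cO[t_0,\dots,t_r,t_{r+1}^{\pm1},\dots,t_d^{\pm1}]/(t_0\cdots t_r-p^q)$$
for some $0\leq r\leq d$ and some rational $q>0$. Its sheaf $\Omega^1_{\log}$ of logarithmic forms is then locally free of rank $d$, and $\Omega^d_{\log}$ restricts to the dualizing sheaf of $\cX_\kappa$.

\begin{thm}[{\cite[Sections 3 and 4]{ck}; \cite{bms} for smooth models}]\label{ck}
Let $\cX$ be a semistable model of relative dimension $d$, with $p$-adic completion $\hat\cX$.
\begin{enumerate}
\item For $i>d$, the sheaf $\mathcal H^i(K)$ is killed by $W(\fm)$.
\item $A\Omega/\tx$ is a commutative algebra in the derived category of $\cO_{\hat\cX}$-modules. After trivializing the Breuil--Kisin twist, its algebra of cohomology sheaves is the exterior algebra on $\Omega^1_{\log}$.
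\item $R\Gamma(\cX_\kappa,A\Omega)$ is a perfect complex of $A$-modules.
\end{enumerate}
\end{thm}

The first statement comes from almost purity, by which $K$ is locally almost isomorphic to the continuous cohomology of a group $\Z_p^d$.

Finally, a proper $\kappa$-scheme of dimension $r$ has \'etale cohomological dimension at most $r$ for sheaves of $\F_p$-vector spaces \cite[Expos\'e X, 5.2]{sga}. This is half of the bound in characteristic zero, and all our inequalities come from it.

\section{The module of a model}\label{s3}

Put $\mathbf H^*(X)=H^*(X)\otimes_{\F_p}C^\flat$, and extend $\beta$, $\int$ and the products $C^\flat$-linearly. For any model $\cX$, Theorem \ref{comp} gives
$$\mathbf H^*(X)=H^*(\cX_\kappa,K/p)[1/\mu].$$

\begin{defn}
We let $\Lambda^*(\cX)$ be the image of $H^*(\cX_\kappa,A\Omega/p)$ in $\mathbf H^*(X)$. It is a graded $\Ob$-submodule.
\end{defn}

\begin{prop}\label{basic}
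For arbitrary models the following hold.
\begin{enumerate}
\item $\beta\Lambda^n(\cX)\subset\Lambda^{n+1}(\cX)$.
\item If $y_i\in\Lambda^*(\cX_i)$, then $y_1\times\dots\times y_s\in\Lambda^*(\cX_1\times_\cO\dots\times_\cO\cX_s)$.
\item $\mu^{n+1}H^n(X)\subset\Lambda^n(\cX)$.
\end{enumerate}
\end{prop}

\begin{proof}
For every complex $P$ of $A$-modules, $H^*(P/p)$ has an $A$-linear Bockstein, natural in $P$. Apply this to
$$R\Gamma(\cX_\kappa,A\Omega)\to R\Gamma(\cX_\kappa,K)[1/\mu]\leftarrow R\Gamma(X,\Z_p)\otimes^L A[1/\mu].$$
The right hand map is an isomorphism mod $p$, and the Bockstein of its source is $\beta\otimes1$. This proves 1.

Let $q_i$ be the projections of the product model $\cX$. The cross product is induced by the map $\bigotimes_iq_i^{-1}K_{\cX_i}\to K_\cX$. The properties of $L\eta_\mu$ give a map $\bigotimes_iq_i^{-1}A\Omega_{\cX_i}\to A\Omega_\cX$ which agrees with it after inverting $\mu$. Reducing mod $p$ proves 2.

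The complex $(\tau_{>n+1}K)/p$ lies in degrees $\geq n+1$. So every element of $H^n(\cX_\kappa,K/p)$ comes from $(\tau_{\leq n+1}K)/p$, and 3 follows from \eqref{trunc}.
\end{proof}

\section{Classes with small support}\label{s4}

\begin{thm}\label{support}
Let $\cX$ be any model of a variety $X$ of dimension $d$. Suppose that $\alpha\in H^n(X)$ vanishes off a closed subset $Z$ of codimension at least $c$. Then
$$v\Big(\int\alpha\cdot y\Big)\geq d-n+c\qquad\text{for all }y\in\Lambda^{2d-n}(\cX).$$
\end{thm}

We first show that elements of $\Lambda^*(\cX)$ become divisible on small subsets of the special fibre.

\begin{lem}\label{div}
Let $\iota:W\to\cX_\kappa$ be a closed subscheme of dimension at most $r$, and let $y\in\Lambda^m(\cX)$. Then the restriction of $y$ to $H^m(W,\iota^{-1}K/p)[1/\mu]$ is $\mu^{m-r}$ times the image of an element of $H^m(W,\iota^{-1}K/p)$.
\end{lem}

\begin{proof}
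Represent $K$ by a complex of flat sheaves of $A$-modules. The terms of $K$ and of $\eta_\mu K$ are $p$-torsion free, so their reductions mod $p$ are computed termwise. Put $L=\iota^{-1}K/p$, whose terms are $\mu$-torsion free, and put $j=m-r$. Define a subcomplex $N$ of $L[1/\mu]$ by
$$N^i=\begin{cases}L^i[1/\mu]&i<j-1,\\ \{x\in L^{j-1}[1/\mu]:\ dx\in\mu^jL^j\}&i=j-1,\\ \mu^jL^i&i\geq j.\end{cases}$$
The map $\iota^{-1}(\eta_\mu K)/p\to L[1/\mu]$ lands in $N$. So the restriction of $y$ comes from $H^m(W,N)$.

The complex $N$ contains $\mu^jL$, and $N/\mu^jL$ is zero in degrees $\geq j$. Its cohomology sheaves are bounded below, because it agrees with $L[1/\mu]/\mu^jL$ in low degrees. Since $W$ has cohomological dimension at most $r$ and $j-1+r<m$, we get $H^m(W,N/\mu^jL)=0$. Thus $H^m(W,\mu^jL)\to H^m(W,N)$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
Let $\iota:W\to\cX_\kappa$ be the special fibre of the closure of $Z$ in $\cX$. The closure is flat and projective over $\cO$, so $\dim W\leq d-c$. A point of the adic space of $X$ that specializes outside $W$ does not lie on $Z$. Hence the image of $\alpha$ in $H^n(\cX_\kappa,K/p)$ vanishes on $\cX_\kappa-W$. It therefore lifts to cohomology with supports in $W$, that is, to a map
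$$\iota_*\Ob\to (K/p)[n],$$
where $\Ob$ is the constant sheaf. Tensoring with $K/p$ and multiplying gives a map $\iota_*\iota^{-1}K/p\to(K/p)[n]$. So multiplication by $\alpha$ factors $\Ob$-linearly as
$$H^{2d-n}(\cX_\kappa,K/p)\to H^{2d-n}(W,\iota^{-1}K/p)\to H^{2d}(\cX_\kappa,K/p).$$
Invert $\mu$ and apply Lemma \ref{div} with $m=2d-n$ and $r=d-c$. We obtain $\alpha y=\mu^{d-n+c}z$, where $z$ is in the image of $H^{2d}(\cX_\kappa,K/p)$. By Theorem \ref{comp}, $\fm\int z\subset\Ob$. The value group is dense, so $v(\int z)\geq0$.
\end{proof}

\section{Weights}\label{s5}

Theorem \ref{support} is useful only when $\Lambda^*(\cX)$ is large. For a semistable model it is self-dual.

\begin{prop}\label{dual}
Let $\cX$ be a semistable model of a variety $X$ of dimension $d$. Then $\Lambda^n=\Lambda^n(\cX)$ is a finite free $\Ob$-module spanning $\mathbf H^n(X)$, and $(y,y')\mapsto\int yy'$ is a perfect pairing
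$$\Lambda^n\times\Lambda^{2d-n}\to\mu^d\Ob .$$
\end{prop}

\begin{proof}
By Theorem \ref{ck}, $P=R\Gamma(\cX_\kappa,A\Omega/p)$ is a perfect complex over the valuation ring $\Ob$. It is thus a sum of shifts of $\Ob$ and of modules $\Ob/a$ with $a\neq0$. Since $H^*(P)[1/\mu]=\mathbf H^*(X)$, the module $\Lambda^*$ is $H^*(P)$ modulo torsion. This gives the first assertion.

We have $P\otimes^L\kappa=R\Gamma(\cX_\kappa,\mathcal E)$, where $\mathcal E=(A\Omega/\tx)\otimes^L_\cO\kappa$. The cohomology sheaves of $\mathcal E$ form the exterior algebra on a vector bundle of rank $d$, whose determinant is the dualizing sheaf $\omega$. The product $\mathcal E\otimes\mathcal E\to\mathcal E\to\omega[-d]$ therefore induces an isomorphism $\mathcal E\to R\mathcal Hom(\mathcal E,\omega)[-d]$, as one sees on cohomology sheaves. The scheme $\cX_\kappa$ is connected and reduced, so $H^d(\cX_\kappa,\omega)=\kappa$. By Serre duality, $H^*(P\otimes^L\kappa)$ vanishes above degree $2d$, is one-dimensional in degree $2d$, and its product into that degree is a perfect pairing.

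By Nakayama's lemma, $P$ has no cohomology above degree $2d$, and $H^{2d}(P)$ is cyclic. This module has rank one, so it is free and equal to $\Lambda^{2d}$. The pairing $P\otimes^LP\to\Lambda^{2d}[-2d]$ is perfect, since it is so over $\kappa$. Hence $\Lambda^n\times\Lambda^{2d-n}\to\Lambda^{2d}$ is perfect.

It remains to compute the number $t$ with $\int\Lambda^{2d}=\mu^t\Ob$. Theorem \ref{support} for $\alpha=1$ and $c=0$ gives $t\geq d$. By part 1 of Theorem \ref{ck}, the cokernel of
$$H^{2d}(\cX_\kappa,(\tau_{\leq d}K)/p)\to H^{2d}(\cX_\kappa,K/p)$$
is killed by $\fm$. Then \eqref{trunc} gives $\fm\mu^dH^{2d}(X)\subset\Lambda^{2d}$, so $t\leq d$.
\end{proof}

From now on we fix a semistable model of each variety that is semistable at $p$.

\begin{defn}
Let $X$ be semistable at $p$, and let $b\in H^n(X)$ be nonzero. The \emph{weight} $w(b)$ is the least $t\in\mathbb Q$ with $\mu^tb\in\Lambda^n$. The \emph{excess} of $b$ is $e(b)=2w(b)-n$.
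\end{defn}

\begin{prop}\label{weights}
Let $X$ be semistable at $p$, of dimension $d$, and let $b\in H^n(X)$ be nonzero.
\begin{enumerate}
\item If $b'\in H^{2d-n}(X)$ and $\int bb'\neq0$, then $e(b)+e(b')\geq0$.
\item If $\beta b\neq0$, then $e(b)\geq e(\beta b)+1$.
\item There is $y\in\Lambda^{2d-n}$ with $v(\int by)=d-w(b)$.
\end{enumerate}
\end{prop}

\begin{proof}
In 1 the number $\int bb'$ lies in $\F_p^\times$, so Proposition \ref{dual} gives $w(b)+w(b')\geq d$. In 2 we have $w(\beta b)\leq w(b)$ by Proposition \ref{basic}, and $\beta$ raises degrees by one. For 3, the element $\mu^{w(b)}b$ belongs to a basis of $\Lambda^n$. By Proposition \ref{dual} it pairs to $\mu^d$ with some $y$.
\end{proof}

The next theorem takes the place of the K\"unneth formula for motivic weights.

\begin{thm}\label{level}
Let $X_1,\dots,X_s$ be semistable at $p$, and let $\alpha\in H^n(X_1\times\dots\times X_s)$. Suppose that, in some multidegree, the K\"unneth component of $\alpha$ is a nonzero product $b_1\times\dots\times b_s$. Then
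$$\ell(\alpha)\geq e(b_1)+\dots+e(b_s).$$
\end{thm}

\begin{proof}
Let $d$ be the dimension of the product, and write $\ell(\alpha)=n-2c$. Choose $y_i$ for $b_i$ as in part 3 of Proposition \ref{weights}. By Proposition \ref{basic}, $y=y_1\times\dots\times y_s$ lies in the module of the product model. That model need not be semistable, but Theorem \ref{support} applies to it. The other K\"unneth components of $\alpha$ pair to zero with $y$, so
$$d-\sum w(b_i)=v\Big(\int\alpha y\Big)\geq d-n+c .$$
Hence $\sum e(b_i)=2\sum w(b_i)-n\leq n-2c$.
\end{proof}

We now need classes of positive excess. A nonzero Bockstein provides one.

\begin{lem}\label{half}
Let $X$ be semistable at $p$, and suppose that $\Z/p$ is a direct summand of $H^*(X,\Z)$. Then some class in $H^*(X)$ has excess at least $1/2$.
\end{lem}

\begin{proof}
Let $(u,u')$ be a dual pair with $j=1$. By Proposition \ref{weights},
$$e(u)+e(u')\geq 1+e(\beta u)+e(u')\geq1.\qedhere$$
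\end{proof}

\section{Curves}\label{s6}

A curve of positive genus also has a class of positive excess, whatever its reduction is. The reason is that the Frobenius of its first $A\Omega$-cohomology group is nonzero over $\kappa$.

\begin{thm}\label{curve}
Let $\Gamma$ be a curve of genus $g\geq1$. Then some nonzero $b\in H^1(\Gamma)$ has $w(b)\geq p/(p+1)$. In particular $w(b)\geq2/3$ and $e(b)\geq1/3$.
\end{thm}

\begin{proof}
Let $\cX$ be the chosen semistable model of $\Gamma$. By Theorem \ref{ck}, the complex $R\Gamma(\cX_\kappa,A\Omega)\otimes^L_A\kappa$ has cohomology only in degrees $0,1,2$, of dimensions at most $1,2g,1$. These numbers bound the ranks in a minimal free complex representing $R\Gamma(\cX_\kappa,A\Omega)$. By Theorem \ref{comp}, its cohomology over the fraction field of $A$ has exactly these dimensions, so its differentials vanish. Hence $M=H^1(\cX_\kappa,A\Omega)$ is free of rank $2g$, and $M/p$ is $\Lambda=\Lambda^1(\cX)$.

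Regard $M$ as a submodule of $H^1(\Gamma,\Z_p)\otimes W(C^\flat)$, on which $\varphi$ acts through the second factor. The Frobenius automorphism of $K$ identifies $A\Omega$ with $L\eta_{\varphi(\mu)}K=L\eta_{\tx}A\Omega$. By \cite[Lemmas 6.9--6.11]{bms}, there are natural maps in both directions between $\tau_{\leq1}L\eta_{\tx}A\Omega$ and $\tau_{\leq1}A\Omega$, whose composites are multiplication by $\tx$. On $H^1$ this gives
$$\tx M\subset\varphi(M)\subset M .$$
So $M/\varphi(M)$ is a finitely generated module over $A/\tx\cong\cO$. It has no $p$-torsion, because $\varphi$ is injective on $M/p\subset\mathbf H^1(\Gamma)$. It is therefore free, of rank $h$ say, and
$$\Lambda/\varphi(\Lambda)\cong(\Ob/\mu^{p-1})^h .$$

Put $H=H^1(\Gamma)\otimes\Ob$, so that $\varphi(H)=H$. The cup product is perfect on $H$ with values in $\Ob$, and perfect on $\Lambda$ with values in $\mu\Ob$. Hence $\det\Lambda=\mu^g\det H$ and $\det\varphi(\Lambda)=\mu^{pg}\det H$. It follows that $h=g$. As $g<2g$, we conclude that $\varphi(\Lambda)\not\subset\fm\Lambda$.

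Let $t$ be the largest weight of a nonzero class in $H^1(\Gamma)$. Then $\mu^tH\subset\Lambda$, and by duality $\Lambda\subset\mu^{1-t}H$. Therefore
$$\varphi(\Lambda)\subset\mu^{p(1-t)}H\subset\mu^{p-(p+1)t}\Lambda .$$
This forces $p-(p+1)t\leq0$.
\end{proof}

\section{Bockstein classes}\label{s7}

\begin{proof}[Proof of part 1 of Main Theorem \ref{main}]
The torsion subgroups of $H^n(X,\Z)$ and $H^{2d+1-n}(X,\Z)$ are dual. So for some $n\geq d+1$ there is a $p$-primary torsion class $t\in H^n(X,\Z)$ with nonzero reduction mod $p$. Choose $a\in H^{2d-n}(X)$ with $\int ta=1$, and choose any model $\cX$ of $X$. By Proposition \ref{basic}, $y_0=\mu^{2d-n+1}a$ lies in $\Lambda^*(\cX)$.

A non-algebraic class stays non-algebraic when it is pulled back to a product, as one sees by restricting to a slice. So it is enough to treat the value $m\in\{3d+4,3d+5\}$ for which $n+m$ is even. Choose $b_i\in H^1(\Gamma_i)$ by Theorem \ref{curve}, and lift it to $\tilde b_i\in H^1(\Gamma_i,\Z)$. Choose $y_i$ for $b_i$ as in part 3 of Proposition \ref{weights}, so that $v(\int b_iy_i)\leq1/3$. Put
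$$\alpha=t\times\tilde b_1\times\dots\times\tilde b_m,\qquad y=y_0\times y_1\times\dots\times y_m .$$
Then $\alpha$ is a torsion class of even degree $n+m$. Suppose that its reduction vanishes off a closed subset of codimension $c$. Theorem \ref{support} for the product model gives
$$2d-n+1+\frac m3\ \geq\ v\Big(\int\alpha y\Big)\ \geq\ (d+m)-(n+m)+c,$$
that is, $c\leq d+1+m/3$. If $\alpha$ were algebraic we could take $c=(n+m)/2\geq(d+1+m)/2$. This would give $m\leq3d+3$, a contradiction.
\end{proof}

For the other parts we play two Bockstein classes against each other, so that the unknown weights of the torsion cancel.

\begin{thm}\label{two}
Let $X_1,\dots,X_s$ be semistable at $p$, with $s\geq3$. Suppose that $\Z/p^j$ is a direct summand of both $H^*(X_1,\Z)$ and $H^*(X_2,\Z)$. For $i\geq3$, let $b_i\in H^*(X_i)$ be a nonzero homogeneous class that lifts to $H^*(X_i,\Z/p^j)$. Then $X_1\times\dots\times X_s$ carries an integral class of even degree, killed by $p^j$ and nonzero mod $p$, whose level is at least
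$$E=e(b_3)+\dots+e(b_s).$$
\end{thm}

\begin{proof}
Let $b$ be the cross product of lifts of the $b_i$. Let $(u_1,u_1')$ and $(u_2,u_2')$ be dual pairs on $X_1$ and $X_2$. The two members of a dual pair have degrees of opposite parity. After exchanging $u_2$ and $u_2'$ if necessary, both of the classes
$$\alpha=\delta(u_1\times u_2\times b),\qquad\alpha'=\delta(u_1'\times u_2'\times b)$$
have even degree.

Now reduce all classes mod $p$. By Lemma \ref{pair}, the reductions of $u_i$, $u_i'$, $\delta u_i$ and $\delta u_i'$ are nonzero. The terms in the Leibniz rule have distinct multidegrees. So $\delta u_1\times u_2\times b$ is a K\"unneth component of $\alpha$, and $\pm u_1'\times\delta u_2'\times b$ is one of $\alpha'$. By Theorem \ref{level},
\begin{align*}
\ell(\alpha)&\geq e(\delta u_1)+e(u_2)+E,\\
\ell(\alpha')&\geq e(u_1')+e(\delta u_2')+E.
\end{align*}
Part 1 of Proposition \ref{weights} gives $e(\delta u_1)+e(u_1')\geq0$ and $e(u_2)+e(\delta u_2')\geq0$. Adding, we get $\ell(\alpha)+\ell(\alpha')\geq2E$. So one of the two classes has level at least $E$.
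\end{proof}

\begin{proof}[Proof of parts 2, 3 and 4 of Main Theorem \ref{main}]
For part 2, let $\Z/p^j$ be any nonzero cyclic $p$-primary summand of $H^*(X,\Z)$. Apply Theorem \ref{two} with $X_1=X_2=X$, with $X_3=\Gamma$, and with the class of Theorem \ref{curve}. That class lifts to integral cohomology, and $E\geq1/3>0$.

For part 4, apply Theorem \ref{two} with $j=1$ and with the classes of Lemma \ref{half}. Then $E\geq(s-2)/2$. Part 3 is the case $s=3$, in which $E>0$.
\end{proof}

\section{Comparison with the Steenrod operations}\label{s8}

The argument of \cite{ah} needs a nonzero class of degree $2p+3$, so it needs varieties whose dimension grows with $p$. Ours does not.

To see this, use the construction of Godeaux and Serre \cite{serre} over $\cO$. Let $\Z/p$ act on a projective space over $\cO$ through a large sum of regular representations. In the special fibre of the quotient, choose a smooth complete intersection surface that avoids the image of the fixed points, and lift its equations. We obtain a surface $S$ with good reduction at $p$ and fundamental group $\Z/p$. The members of a dual pair on $S$ have degrees $1$ and $2$. So the non-algebraic class on $S^3$ given by Theorem \ref{two} has degree $4$ or $6$.

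Every $p$-primary differential in the Atiyah--Hirzebruch spectral sequence for complex cobordism raises degrees by at least $2p-1$. For $p\geq5$ these differentials vanish on our class, since $S^3$ has real dimension $12$. The class therefore lifts to complex cobordism, and the obstructions of \cite{ah,t} vanish on it.

We close with some remarks on the scope of the results.

\begin{rmk}
A class in the image of the motivic cohomology group $H^{n,q}(X,\F_p)$ is supported in codimension at least $n-q$, so its level is at most $2q-n$. Thus the class of degree $n$ in part 4 does not come from any motivic weight below $n/2+(s-2)/4$. For a product of $s$ infinite lens spaces the same linear growth is read off from \cite{v,nie}.
\end{rmk}

\begin{rmk}
In a smooth projective family over a connected base, the locus where a locally constant class is algebraic is locally a countable union of closed analytic subsets. So the failure of the integral Hodge conjecture in parts 2 and 3 passes to very general deformations of the factors. It is enough that one member of each family be semistable at $p$.
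\end{rmk}

\begin{rmk}
Let $X$ be semistable at $p$, and let $p^j>1$ be the least order of a cyclic $p$-primary summand of $H^*(X,\Z)$. Then every mod $p$ class lifts to $\Z/p^j$. If some class has negative excess, another has positive excess by Proposition \ref{weights}. So Theorem \ref{two} shows that the integral Hodge conjecture fails on $X^3$ unless every nonzero homogeneous class has excess zero. Lemma \ref{half} rules out this exception when $j=1$. We cannot rule it out when $j>1$, because we have no analogue of part 1 of Proposition \ref{basic} for the higher Bocksteins.
\end{rmk}

\begin{rmk}
We have not been able to remove semistability from parts 2, 3 and 4. For the factors with torsion it is used only through the self-duality in Proposition \ref{dual}. The semistable reduction conjecture would extend these three parts to all varieties with the stated torsion.
\end{rmk}

\end{document}
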